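\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\tD}{\widetilde D}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Defocusing Schr\"odinger flows: Physical Vacuum and Type II Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the defocusing nonlinear Schr\"odinger equation with power $2m+1$ that follow an isentropic Euler flow with an accelerating vacuum interface (a ``physical vacuum''). There are two results.
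\begin{itemize}
\item Every smooth irrotational flow of this kind on a bounded moving domain is a semiclassical limit of Schr\"odinger flows, in any dimension and without symmetry. We justify an expansion to all orders, in which the interface is resolved by a Painlev\'e-type layer of width $\ep^{2/3}$.
\item For $d\geq3$ and large $m$, a self-similar collapsing cavity is the profile of a type II blowup solution with smooth data of finite energy. Given any $r>1$, its $H^r$ norm blows up once $m$ is large enough.
\end{itemize}
The earlier semiclassical theory excludes accelerating interfaces, and type II blowup was known only for $d\geq5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Madelung transform turns the defocusing Schr\"odinger equation into the isentropic Euler system with one extra term, the quantum pressure. When this term is small the two evolutions stay close, and this is well understood if the sound speed is smooth on all of space. A gas that pushes its own boundary into a vacuum is different. Its sound speed has a square root singularity at the interface \cite{liu}, and the quantum pressure is infinite there.

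We show that Schr\"odinger flows nevertheless follow such Euler flows, and we use this to answer two questions. The first is whether the semiclassical limit can be justified across a physical vacuum. The second is whether solutions in three and four dimensions can blow up faster than the self-similar rate, with growth of norms below the scaling-critical one. Both answers are affirmative. For the second we adapt the phase plane scheme that Jenssen \cite{je} used for one-dimensional vacuum flows.

Section \ref{setup} fixes the setting and Section \ref{results} states the results. Sections \ref{odes}--\ref{crit} construct the self-similar flow. Sections \ref{layer}--\ref{approx} build approximate solutions, and Section \ref{stab} proves their linear stability. The theorems are proved in Sections \ref{I}--\ref{II}.

\section{Schr\"odinger flows and Euler flows}\label{setup}
For an integer $m\geq1$ we consider
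\begin{equation}\label{nls}
i\ep\psi_t+\tfrac{\ep^2}2\Delta\psi=|\psi|^{2m}\psi,\qquad x\in\RR^d,
\end{equation}
and we put
\[\nu:=1/m,\qquad \delta:=\ep^{2/3}.\]
For $\psi=e^{\sigma+i\phi/\ep}$, the left side of \eqref{nls} minus the right side is $(i\ep\cC-\cB)\psi$, where
\begin{equation}\label{BC}
\cB=\phi_t+\tfrac12|\nabla\phi|^2+e^{2m\sigma}-\tfrac{\delta^3}2(\Delta\sigma+|\nabla\sigma|^2),\qquad
\cC=\sigma_t+\nabla\phi\cdot\nabla\sigma+\tfrac12\Delta\phi .
\end{equation}
At $\delta=0$, with $\Phi=\phi$ and $h=e^{2m\sigma}$, the equations $\cB=\cC=0$ are those of potential isentropic flow:
\begin{equation}\label{euler}
\Phi_t+\tfrac12|\nabla\Phi|^2+h=0,\qquad Dh+mh\Delta\Phi=0,\qquad D:=\partial_t+u\cdot\nabla,\quad u:=\nabla\Phi .
\end{equation}
The density is $h^\nu$, the sound speed is $\sqrt{mh}$, and the adiabatic exponent is $m+1$.

\subsection{Vacuum flows}
Let $\Omega$ be a space-time domain with smooth lateral boundary $\Gamma$. A \emph{vacuum flow} is a solution of \eqref{euler} that is smooth on $\Omega\cup\Gamma$, with $h>0$ in $\Omega$ and with $h=0$, $\nabla h\neq0$ on $\Gamma$. The field $D$ is then tangent to $\Gamma$. We treat:
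\begin{itemize}
\item Case (I): a given vacuum flow on $0\leq t\leq T$ with $\Omega$ bounded, and $\ep\downarrow0$;
\item Case (II): the self-similar vacuum flow of Proposition \ref{cavity}, on $\Omega=\{t\geq0,\ |x|>t^{1/\lambda}\}$ with $\lambda>2$, where $\ep=1$ and $t\downarrow0$.
\end{itemize}
For the local theory of vacuum flows see \cite{cs,jm,it}. A global example of Case (I) is $u=x\dot R/R$, $h=R^{-dm}(1-|x|^2/R^2)$, with $\ddot R=2R^{-1-dm}$.

In Case (II) the small parameter comes from scaling. If $\psi$ solves \eqref{nls} with $\ep=1$, then
\begin{equation}\label{scale}
\psi^\mu(t,x):=\mu^{\nu(\lambda-1)}\psi(\mu^\lambda t,\mu x)\quad\text{solves \eqref{nls} with}\quad\ep=\mu^{\lambda-2}.
\end{equation}
We call $f$ \emph{homogeneous} of degree $n$ if it is radial and $f(\mu^\lambda t,\mu x,\mu^{2-\lambda}\ep)=\mu^nf(t,x,\ep)$. Thus $\Phi$ has degree $2-\lambda$ and $h$ has degree $2-2\lambda$.

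\subsection{Interface coordinates}
Extend $\Phi$ smoothly to all $x$, with compact support in Case (I) and homogeneously in Case (II). Define $h$ outside $\Omega$ by the first equation in \eqref{euler}. The second equation then holds outside $\Omega$ up to an error that is flat at $\Gamma$.

Choose a smooth function $s$, positive in $\Omega$ and negative off $\overline\Omega$, with $s=h|\nabla h|^{-2/3}$ near $\Gamma$. Put
\[k:=h/s,\qquad \omega:=Ds/s,\qquad z:=s/\delta .\]
Both $k$ and $\omega$ are smooth, $k>0$ near $\overline\Omega$, and $k=|\nabla s|^2$ on $\Gamma$. Choose also a smooth $\zeta\geq0$, vanishing near $\overline\Omega$, such that
\begin{equation}\label{zeta}
\zeta-h\asymp|s|\qquad\text{off }\Omega .
\end{equation}
In Case (I) we take $s$ and $\zeta$ constant for large $|x|$. In Case (II) we take them homogeneous, so that $z$ has degree zero.

Near $\Gamma$ we use coordinates $(s,\xi)$, where $\xi$ is a retraction onto $\Gamma$ at fixed $t$ (the radial one in Case (II)). We fix a cut-off $\chi_0$ supported in this collar and equal to $1$ near $\Gamma$, of degree zero in Case (II). We also fix a smooth $\chi:\RR\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

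\section{Main results}\label{results}
Let $W$ be the positive solution of
\begin{equation}\label{HM}
\tfrac12W''+zW=W^{2m+1},\qquad W(-\infty)=0,\qquad W\sim z^{\nu/2}\ \text{ as }z\to+\infty .
\end{equation}
Hastings and McLeod \cite{hm} proved that for each $\alpha>0$ the problem $y''-xy=2y|y|^\alpha$, $y(+\infty)=0$, $y\sim(-x/2)^{1/\alpha}$ as $x\to-\infty$, has a unique solution, and that this solution is positive. Rescaling with $\alpha=2m$ gives $W$. For $m=1$, \eqref{HM} is the second Painlev\'e equation.

\subsection{Case (I): the semiclassical limit}
Let $L:=\log(1/\delta)$.

\begin{theorem}\label{thm1}
Let $d,m\geq1$ and let $(\Phi,h)$ be as in Case (I). For small $\ep$ there is a function $\psi_a=ae^{i\phi/\ep}$, with the complete expansion of Proposition \ref{formal}, such that the following holds on $[0,T]$.
\begin{itemize}
\item[(a)] We have $\phi=\Phi+O(\delta^{1+\nu}L^C)$ and
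\[a=(\delta k)^{\nu/2}\,W(s/\delta)\,\bigl(1+O(\delta^\nu L^C)\bigr)\qquad\text{where }s\geq-\delta L,\]
while $a=O(\ep^\infty)$ elsewhere.
\item[(b)] For each integer $n>d/2$ there is an $M$ with the following property. If $N\geq2M$, $\ep$ is small, and $\|\psi_0-\psi_a(0)\|_{H^n}\leq\ep^N$, then the solution of \eqref{nls} with datum $\psi_0$ exists on $[0,T]$ and $\|\psi(t)-\psi_a(t)\|_{H^n}\leq\ep^{N-M}$.
\item[(c)] Let $\psi$ be any $H^\infty$ solution of \eqref{nls}, let $\rho=|\psi|^2$, and set
\[\mathcal M:=\int\tfrac12|(\ep\nabla-iu)\psi|^2+R\,dx,\qquad R:=\frac{\rho^{m+1}}{m+1}-(h-\zeta)\rho+\frac m{m+1}(h-\zeta)_+^{1+\nu}.\]
Then $\mathcal M(t)\leq C(\mathcal M(0)+\ep^2)$ as long as $\psi$ exists. In particular, if $\mathcal M(0)\to0$, then the density and momentum of $\psi$ converge in $L^1$ to those of the Euler flow.
\end{itemize}
\end{theorem}

For the cubic equation, (a) and (b) give $\psi=\sqrt{\delta k}\,W(s/\delta)e^{i\Phi/\ep}(1+o(1))$ uniformly in the fluid and across the layer.

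\subsection{Case (II): type II collapse}
For $\ep=1$ the critical Sobolev index is $d/2-\nu$. Blowup is of type I if $\|\psi(t)\|_{L^\infty}^{2m}=O((T-t)^{-1})$, and of type II otherwise.

\begin{theorem}\label{thm2}
Let $d\geq3$. For every sufficiently large integer $m$ there are $\lambda\in(2,d)$, $T>0$, and a radial solution $\psi\in C^\infty([0,T);H^\infty(\RR^d))$ of \eqref{nls} with $\ep=1$ such that, as $t\uparrow T$:
\begin{itemize}
\item[(a)] $\|\psi(t)\|_{L^\infty}^{2m}\asymp(T-t)^{-2+2/\lambda}$, so the blowup is of type II;
\item[(b)] $\|\psi(t)\|_{\dot H^r}\geq c_r(T-t)^{\frac1\lambda[\frac d2-(\lambda-1)(r+\nu)]}$ for each $r\geq1$;
\item[(c)] $\psi=O((T-t)^\infty)$ on $\{|x|\leq b(T-t)^{1/\lambda}\}$ for each $b<1$.
\end{itemize}
Moreover, $\lambda\to1+d/2$ as $m\to\infty$. Consequently, for any $r>1$, the $H^r$ norm blows up for all large $m$.
\end{theorem}

\begin{remark}
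The last assertion is false for $r=1$, by conservation of mass and energy. We do not compute the threshold for $m$, and we make no claim about the stability of the solutions in Theorem \ref{thm2}.
\end{remark}

\subsection{Physical interpretation}
For large $m$ the fluid is nearly incompressible. An empty ball in an incompressible fluid closes according to Rayleigh's law $R\sim(T-t)^{2/(d+2)}$, which says that the kinetic energy $R^d\dot R^2$ is constant \cite{ra}. The quantum pressure has relative size $(R\dot R)^{-2}$, and this tends to zero precisely when $d>2$. Slight compressibility makes the collapse leave some energy behind, but changes the exponent very little. This is why the blowup reaches almost down to the energy space.

\subsection{Connections to other works}
The semiclassical limit was justified by G\'erard \cite{ge} for analytic data, by Grenier \cite{gr} for Sobolev data, and by Alazard and Carles \cite{ac} for higher powers in the presence of zeros. See also Lin and Zhang \cite{lz} and Chiron and Rousset \cite{cr}. In these works the limiting sound speed is smooth wherever it vanishes, which excludes a physical vacuum. The Painlev\'e layer was predicted in \cite{dps} and justified for trapped ground states in \cite{gp,ks}. To our knowledge it has not been justified along a time-dependent Euler flow. Part (c) of Theorem \ref{thm1} adapts the modulated energy of \cite{lz,ac}; the main work is in (a) and (b).

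Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs} obtained type II blowup for $(d,2m+1)=(5,9)$, $(6,5)$, $(8,3)$, $(9,3)$ from smooth Euler implosions; see \cite{cgss} for non-radial data. Their exponents satisfy $\lambda<\sqrt d$ in this range, and they point out that the condition $\lambda>2$ rules out $d=3,4$. Buck, Carballeira, G\'omez-Serrano and Shi \cite{bcgs} proved, with computer assistance, that blowup does occur for $(3,27)$, $(4,9)$ and $(5,7)$. Stable blowup on a twelve-dimensional torus is proved in \cite{oa}. The solutions in \cite{bcgs,oa} are of type I. What is new in Theorem \ref{thm2} is the faster rate in dimensions three and four, and the loss of every Sobolev bound above the energy as $m\to\infty$.

Self-similar cavities go back to Hunter \cite{hu}; see \cite{laz,jt}. Kim \cite{kim} constructs smooth ones in a different range of adiabatic exponents, under a non-degeneracy condition. As in \cite{je}, our trajectory leaves the vacuum along a separatrix, crosses the sonic line at a triple point, and ends at a star point. Here the triple point is a saddle, and the connection selects $\lambda$.

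We also use three familiar devices. Two-scale expansions are organized as in Melrose's calculus; see \cite{gri}. The perturbation is divided by the background as in \cite{lm}. An approximate solution of infinite order is corrected starting from the singular time, as Shao, Wei and Zhang \cite{swz} do for the wave equation.

\section{Similarity ODEs and outline}\label{odes}
\subsection{Similarity ODEs}
Let $\beta=1/\lambda$ and $y=|x|t^{-\beta}$. The ansatz
\[u=\frac x{\lambda t}V(y),\qquad mh=\frac{|x|^2}{\lambda^2t^2}Z(y)\]
reduces the Euler system to
\begin{equation}\label{ode}
\Lambda\,yV'=G,\qquad\Lambda\,yZ'=F,\qquad\Lambda:=Z-(1-V)^2,
\end{equation}
where, with $V_*:=2\nu(\lambda-1)/d$,
\begin{align*}
G&=V(1-V)(\lambda-V)-dZ(V-V_*),\\
F&=Z\bigl\{mV[(d-1)V-(d-\lambda)]+2(1-V)(\lambda-V)-2Z\bigr\}.
\end{align*}
On the sonic curve $\Lambda=0$ we have $\nu F=(1-V)G$.

\begin{proposition}\label{cavity}
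Let $d\geq3$. For all large $m$ there are $\lambda(m)\in(2,d)$, with $\lambda(m)\to1+d/2$, and a real analytic solution of \eqref{ode} on $[1,\infty)$ such that:
\begin{itemize}
\item[(i)] $(V,Z)(1)=(1,0)$, $Z'(1)>0$, and $Z>0$ for $y>1$;
\item[(ii)] for some $y_s>1$, $\Lambda$ is positive on $(1,y_s)$, negative on $(y_s,\infty)$, and has a simple zero at $y_s$, where $V<1$;
\item[(iii)] the flow has a homogeneous potential $\Phi$, and $(\Phi,h)$ is smooth up to $t=0$, with $h>0$, for $x\neq0$.
\end{itemize}
\end{proposition}

\subsection{Outline of construction}
After Proposition \ref{cavity} the two cases are handled together.
\begin{itemize}
\item We remove the errors $\cB,\cC$ alternately in the fluid and in the layer $s\sim\delta$. Each cycle gains a factor $\delta^\nu$.
\item We show that the linearized Schr\"odinger equation has an energy whose growth rate is bounded uniformly in $\ep$.
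\item Comparing this energy with Sobolev norms costs only powers of $\ep$. These are harmless, since the error is $O(\ep^\infty)$.
\end{itemize}

\section{Critical points and the cavity trajectory}\label{crit}
We prove Proposition \ref{cavity}. Orbits are those of the vector field $(G,F)$. Along them $y$ increases where $\Lambda>0$ and decreases where $\Lambda<0$.

\subsection{Critical point $P_1=(1,0)$}
In the variables $(V,X)$, $X:=\nu Z$, the field $(\nu G,\nu^2F)$ is polynomial in $(V,X,\nu,\lambda)$. Its eigenvalues at $P_1$ are $\lambda-1$ and $-\nu(\lambda-1)$. The unstable manifold is therefore an analytic curve that depends $C^1$-continuously on $(\nu,\lambda)$, up to and including $\nu=0$. Call its branch in $\{X>0\}$ the \emph{separatrix}. Along orbits,
\begin{equation}\label{slope}
\frac{dX}{dV}=\frac{V[(d-\lambda)-(d-1)V]+2X-2\nu(1-V)(\lambda-V)}{d(V-V_*)-V(1-V)(\lambda-V)/Z}.
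\end{equation}
At $\nu=0$ the denominator is $dV$. The separatrix is then the graph of
\[X_\lambda(V)=V^{2/d}\Bigl[\tfrac12\bigl(1-V^{2-2/d}\bigr)-\tfrac{d-\lambda}{d-2}\bigl(1-V^{1-2/d}\bigr)\Bigr],\]
as long as this function is positive. Let $\lambda_0=1+d/2\in(2,d)$. For $\lambda\geq\lambda_0$ we have $X_\lambda>0$ on $(0,1)$. As $V\downarrow0$, the bracket has a limit with the sign of $\lambda-\lambda_0$.

Fix a small $V_1>0$. Then fix an arbitrarily short interval $[\lambda_-,\lambda_+]\subset(2,d)$, with $\lambda_0$ in its interior, on which
\[\lambda^2>d,\qquad V_1<\tfrac{d-\lambda}{2(d-1)},\qquad X_\lambda\geq c(1-V)\ \text{ for }V\in[V_1,1].\]
For large $m$ the separatrix reaches $V=V_1$ with $Z\geq cm$, and $\Lambda>0$ along the way. The function $d\log y/dZ=\Lambda/F$ is analytic and positive at $P_1$. So $P_1$ corresponds to a finite value of $y$, which we normalize to $1$, and (i) holds there.

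\subsection{Critical point $P_2$}
Let $V_2$ be the smaller root of $V(\lambda-V)=d(1-V)(V-V_*)$ and let $Z_2=(1-V_2)^2$. Then $F$, $G$ and $\Lambda$ all vanish at $P_2=(V_2,Z_2)$. As $m\to\infty$,
\[mV_2\to\frac{2(\lambda-1)}{d-\lambda},\qquad\frac{V_*}{V_2}\to1-\frac\lambda d,\qquad
\frac{\partial(mG,F)}{\partial(mV,Z)}(P_2)\to\begin{pmatrix}\lambda-d&-\frac{2\lambda(\lambda-1)}{d-\lambda}\\ \lambda-d&-2\end{pmatrix}.\]
This matrix has negative entries and determinant $2(d-\lambda^2)<0$. Hence $P_2$ is a saddle for large $m$, and its stable direction has positive slope. The two stable branches start out in
\[\mathcal R_+=\{V_2<V\leq V_1,\ Z>Z_2\}\qquad\text{and}\qquad\mathcal R_-=\{V<V_2,\ 0<Z<Z_2\}.\]
For $V\leq V_1$ the function $F/Z$ decreases in both variables. On $\overline{\mathcal R}_+$ so does $G$, since $G_V\leq\lambda-dZ_2<0$ and $V>V_*$. It follows that:
\begin{itemize}
\item $F<0$, $G<0$ and $\Lambda>0$ on $\overline{\mathcal R}_+\setminus\{P_2\}$;
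\item $F>0$ and $\Lambda<0$ in $\mathcal R_-$, and $G>0$ on its right side.
\end{itemize}

\subsection{Connecting $P_1$ to $P_2$}
The separatrix enters $\mathcal R_+$. It then leaves transversally through the bottom, or leaves transversally through the left side, or converges to $P_2$. The first two alternatives are open conditions on $\lambda$.

Let $\lambda=\lambda_-$, and pick $V_3\in(0,V_1)$ with $X_\lambda(V_3)<0$. In $\mathcal R_+$ the numerator in \eqref{slope} is positive and the denominator lies in $(0,dV)$. So the slope is at least its value at $\nu=0$, minus $2\nu\lambda/(dV)$. If the separatrix stayed in $\mathcal R_+$ until $V=V_3$, Gronwall's inequality would give $X\leq X_\lambda(V_3)+o(1)<0$ there. It therefore leaves through the bottom.

Let $\lambda=\lambda_+$, and pick $\lambda'\in(2,\lambda)$. On the ray $X=AV$, $V\geq V_2$, we have $Z\geq cA$. For $A$ and $m$ large, the denominator in \eqref{slope} is at least $\lambda'V$ on this ray, so
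\[dX/dV\leq(d+2A)/\lambda'<A .\]
Thus orbits in $\mathcal R_+$ cannot cross the ray from above. Since $X_\lambda/V\to\infty$ as $V\downarrow0$, the separatrix is above the ray at some fixed $V>0$ when $m$ is large. It therefore leaves through the left side.

By connectedness, the separatrix converges to $P_2$ for some $\lambda\in(\lambda_-,\lambda_+)$. We continue it along the other stable branch. The stable manifold is analytic, and both $\Lambda$ and $G$ have simple zeros along it at $P_2$. Hence $d\log y/dV=\Lambda/G$ is analytic and negative there, and $P_2$ is crossed analytically at a finite $y=y_s$.

\subsection{Critical point $P_0=(0,0)$}
In $\mathcal R_-$, increasing $y$ means following $-(G,F)$. The orbit cannot leave $\mathcal R_-$, and $Z$ decreases along it. It is bounded, because $G<0$ for very negative $V$. Its limit set is compact and invariant, and lies in $\{Z=0,\ V\leq V_2\}$. So the orbit tends to $P_0$. Near this point,
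\[yV'=-\lambda V+O(V^2+Z),\qquad yZ'=Z\bigl(-2\lambda+O(|V|+Z)\bigr).\]
With $\tau=y^{-\lambda}=t/|x|^\lambda$, it follows that $V=O(\tau)$ and that $Z/\tau^2$ has a positive limit. The pair $(V/\tau,Z/\tau^2)$ solves an ODE that is regular at $\tau=0$, so $u$ and $h$ are smooth up to $t=0$. Finally,
\[\Phi=\bigl(x\cdot u-\lambda t(\tfrac12|u|^2+h)\bigr)/(2-\lambda)\]
is the required potential. Shrinking $[\lambda_-,\lambda_+]$ gives $\lambda(m)\to\lambda_0$. \qed

\section{The interface layer}\label{layer}
From now on $m$ is fixed, and the indices $i,j$ lie in $\nu\mathbb Z$. Let $\cI^j$ be the space of smooth functions $F(z,\xi)$ on $\RR\times\Gamma$ whose derivatives are all polynomially bounded as $z\to-\infty$, and which satisfy
\[F\sim\sum_{n\geq0}z^{-j-n\nu}p_n(\log z,\xi)\qquad\text{as }z\to+\infty .\]
Here and below the $p_n$ are polynomials in their first argument, and expansions may be differentiated termwise. Put $S=\log W$.

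\begin{lemma}\label{inner}
\begin{itemize}
\item[(i)] $W\sim z^{\nu/2}(1+\sum_{n\geq1}c_nz^{-3n})$ as $z\to+\infty$. As $z\to-\infty$, $S'\sim\sqrt{2|z|}$ and all derivatives of $S$ are polynomially bounded.
\item[(ii)] For $f\in\cI^j$, the equation $\mathcal L\alpha:=-\frac12\alpha''-S'\alpha'+2mW^{2m}\alpha=f$ has a solution $\alpha\in\cI^{j+1}$.
\item[(iii)] For $f\in\cI^{1+\nu}$, the equation $\frac12\vartheta''+S'\vartheta'=f$ has a solution $\vartheta\in\cI^{\nu-1}$.
\item[(iv)] There is a $\theta\in\cI^{\nu-1}$ with $\theta(0)=0$ and $\frac12\theta''+S'\theta'=\frac\nu2-zS'$. It satisfies $|\theta^{(n)}|\leq C\langle z\rangle^{2-n}$ for $n\leq2$, and $|\theta'''|\leq C\langle z\rangle^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use a decay principle at $+\infty$. Suppose that $\alpha$ is polynomially bounded and that $\alpha''+b\alpha'-c\alpha=O(z^{-N})$, with $b$ bounded and $c\geq c_0z$, $c_0>0$. Comparison with $Az^{-N}+\eta e^z$, $\eta\downarrow0$, gives $\alpha=O(z^{-N})$. In the applications, bounds on derivatives then follow from the equation and interpolation.

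(i) The $c_n$ are found recursively from \eqref{HM}. The difference between $W$ and a partial sum solves an equation of the above type with $c\sim4mz$, which proves the expansion. At $-\infty$, $W$ is the decaying solution of $W''=2(|z|+W^{2m})W$. This gives the asymptotics of $S'$. The remaining bounds follow from $S''=2W^{2m}-2z-S'^2$.

(ii) The term $2mW^{2m}\alpha$ dominates at $+\infty$, so there is a formal solution in $\cI^{j+1}$. After subtracting an asymptotic sum of it, we may assume $f=O(z^{-\infty})$ at $+\infty$. Consider the Hilbert space with norm
\[\|\alpha\|^2=\int W^2\bigl(\tfrac12\alpha'^2+2mW^{2m}\alpha^2\bigr)dz .\]
Since $W$ increases on $z\leq0$, we have $|\alpha(z)|\leq C(1+|z|^{1/2}/W(z))\|\alpha\|$ there. Thus $\alpha\mapsto\int W^2f\alpha$ is a bounded functional, and the Riesz theorem gives a solution. Testing with functions that are constant near $-\infty$ yields
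\[\alpha'=2W^{-2}\int_{-\infty}^zW^2\,(2mW^{2m}\alpha-f).\]
As $W^{2m}\alpha$ is bounded for $z\leq0$, all derivatives of $\alpha$ are polynomially bounded there. At $+\infty$ the decay principle applies. The construction is linear and $\mathcal L$ does not depend on $\xi$, so the same holds for $\xi$-derivatives.

(iii) Take $\vartheta'=2W^{-2}\int_{-\infty}^zW^2f\in\cI^\nu$ and integrate from $0$.

(iv) Let $I=W^{-2}\int_{-\infty}^zW^2$, so that $I'=1-2S'I$, and take $\theta'=(1+\nu)I-z\in\cI^\nu$. As $z\to-\infty$, (i) gives $I=O(|z|^{-1/2})$ and $S''=O(|z|)$. Hence $I'=O(1)$ and $I''=O(|z|^{1/2})$.
\end{proof}

\section{The linearized Euler system}\label{outer}
Let $\cO^j$ be the space of smooth functions $G$ on $\Omega$ with
\[G\sim\sum_{n\geq0}s^{j+n\nu}p_n(\log s,\xi)\qquad\text{as }s\downarrow0 .\]
We allow elements of $\cI^j$ and $\cO^j$ to depend polynomially on $\log\delta$.

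In Case (II), fix a smooth positive function $\varrho(t,x)$ of degree $\lambda$, equal to $t$ for $y\leq2y_s$ and to $|x|^\lambda$ for large $y$. The quantity
\[\hat\delta:=\delta\varrho^{2(1-2\beta)/3}\]
has degree zero, and in this case we let $L:=\log(1/\hat\delta)$. In Case (I), $\hat\delta:=\delta$.

\begin{lemma}\label{lin}
For $f_1\in\cO^0$ and $f_2\in\cO^{-1}$, the system
\begin{equation}\label{lineul}
D\vartheta+2mh\varsigma=f_1,\qquad D\varsigma+\tfrac\nu{2h}\nabla h\cdot\nabla\vartheta+\tfrac12\Delta\vartheta=f_2
\end{equation}
has a solution with $\vartheta\in C^\infty(\Omega\cup\Gamma)+\cO^1$ and $\varsigma\in\cO^{-1}$. In Case (II) the data are assumed homogeneous, with matching degrees, and the solution is homogeneous.
\end{lemma}

Put $\varsigma=(f_1-D\vartheta)/(2mh)$. Then \eqref{lineul} becomes
\[P\vartheta:=mh\Delta\vartheta+\nabla h\cdot\nabla\vartheta-(D+m\Delta\Phi)D\vartheta=f,\qquad f:=2mhf_2-(D+m\Delta\Phi)f_1\in\cO^0 .\]
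In the collar,
\begin{equation}\label{normal}
P=k^2(ms\partial_s^2+\partial_s)+P',
\end{equation}
where $P'$ is a polynomial in vector fields tangent to $\Gamma$, with smooth coefficients. For $j\geq0$, the operator $ms\partial_s^2+\partial_s$ maps the functions $s^{j+1}p(\log s,\xi)$ bijectively onto the functions $s^jp(\log s,\xi)$. So there is a formal solution in $\cO^1$. After subtracting an asymptotic sum of it, we may assume that $f$ is smooth and flat at $\Gamma$. It remains to find a smooth $\vartheta$.

\subsection{Proof in Case (I)}
Pass to Lagrangian coordinates, with Jacobian $J$, and let $h_0=h(0,\cdot)$, so that $h=h_0J^{-m}$. The equation reads
\[\partial_t\bigl(h_0^{\nu-1}J^m\partial_t\vartheta\bigr)-\operatorname{div}\bigl(h_0^\nu A\nabla\vartheta\bigr)=-h_0^{\nu-1}J^mf,\]
where the matrix $A$ is smooth, symmetric and positive definite. Extend $J$, $A$ and $f$ to $t\in[-1,T]$, with $f=0$ near $t=-1$. Let $\mathcal V$ be the completion of the functions smooth up to the boundary in the norm
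\[\Bigl(\int h_0^\nu|\nabla\vartheta|^2+h_0^{\nu-1}\vartheta^2\Bigr)^{1/2}.\]
We use the standard variational theory of such equations \cite[Ch.~3, \S8]{lima}, together with differentiation in $t$. For each source in $C^\infty([-1,T];\mathcal V')$ that vanishes near $t=-1$, it gives a unique solution in $C^\infty([-1,T];\mathcal V)$ that vanishes near $t=-1$. This solution depends smoothly on parameters in the coefficients.

Compose $\vartheta$ with the flows of finitely many vector fields tangent to the boundary. The result solves an equation of the same form, with coefficients that are smooth in the flow parameters. Differentiating in these parameters (the device of \cite{an}) shows that $Y\vartheta\in C^\infty([-1,T];\mathcal V)$ for every product $Y$ of tangent vector fields. Sobolev's inequality on dyadic strips in $s$ then gives $\partial_sY\vartheta=O(s^{-(1+\nu)/2})$, and hence $Y\vartheta=O(|\log s|)$.

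By \eqref{normal}, $m\partial_s(s^\nu\partial_s\vartheta)=s^{\nu-1}g$, where $g=k^{-2}(f-P'\vartheta)$. Thus $s^\nu\partial_s\vartheta$ has a limit at $s=0$. The limit is zero, because test functions need not vanish on the boundary. Therefore
\[\partial_s\vartheta(s,\xi)=\nu\int_0^1\tau^{\nu-1}g(\tau s,\xi)\,d\tau .\]
By induction on $n$, this gives $\partial_s^nY\vartheta=O(|\log s|)$ for all $n$ and $Y$. So $\vartheta$ is smooth up to $\Gamma$. \qed

\subsection{Proof in Case (II)}
Define $P_\kappa$ by $P(\varrho^\kappa g(y))=\varrho^{\kappa-2}P_\kappa g$. This is an ordinary differential operator on $1\leq y\leq\infty$, polynomial in $\kappa$; at infinity we use the coordinate $y^{-\lambda}$. It is singular only at $y=1$ and $y=y_s$. For $y\leq2y_s$,
\[P_\kappa g=\beta^2y^2\Lambda\,g''+(b-2\kappa U)g'-\kappa(\kappa+c)g,\qquad U:=\beta y(V-1).\]
The functions $b,c$ are analytic and independent of $\kappa$, and $b(1)>0$, $U(1)=0$, $U(y_s)<0$.

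Let $\ell$ be the constant multiple of $\log\hat\delta$ in which $\log\varrho$ has coefficient one. We must solve
\begin{equation}\label{module}
P_{\kappa_0+\partial_\ell}\,g=\tilde f
\end{equation}
for a given $\kappa_0$, in the class of polynomials in $\ell$ with coefficients smooth in $y$. Note that if $e$ is holomorphic near $\kappa_0$ and not identically zero, then $e(\kappa_0+\partial_\ell)$ maps $\mathbb C[\ell]$ onto itself.

\emph{Local solutions.} In the Taylor recursion at $y_s$, the coefficient of order $n+1$ is multiplied by
\[(n+1)\bigl[n(\beta^2y^2\Lambda)'+b-2\kappa U\bigr]\big|_{y=y_s},\qquad\kappa=\kappa_0+\partial_\ell .\]
This operator is onto, and it fails to be invertible for at most one $n$. So there is a formal solution of bounded degree in $\ell$. A linear system with a simple pole and a flat source has a flat local solution, by contraction in a space weighted with a high power of the distance to the pole. Hence \eqref{module} has a smooth solution on $(1,\infty]$. Since $\tilde f$ is flat at $y=1$, it also has one on $[1,y_s)$.

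\emph{Matching.} The Frobenius method gives solutions $g_1$ on $[1,y_s)$ and $g_2$ on $(1,\infty]$ of $P_\kappa g=0$, with $g_1(1)=g_2(y_s)=1$. The first is entire in $\kappa$. The second is meromorphic, with no poles for $\kappa$ large and negative.

For such $\kappa$ they are linearly independent. Otherwise there would be a smooth solution on $[1,y_s]$ with a positive maximum. But the zeroth order coefficient of $P_\kappa$ is negative, and the first order coefficient is positive at $1$ and negative at $y_s$. So $P_\kappa g<0$ at the maximum, wherever it lies, which is impossible.

Multiply $g_2$ by a power of $\kappa-\kappa_0$ to remove any pole at $\kappa_0$. The Wronskian of $g_1,g_2$ at a fixed point of $(1,y_s)$ is then holomorphic near $\kappa_0$ and not identically zero. By Cramer's rule, the Wronskian matrix evaluated at $\kappa_0+\partial_\ell$ maps $\mathbb C[\ell]^2$ onto itself. We can therefore add terms $g_n(\kappa_0+\partial_\ell,y)p_n(\ell)$, $n=1,2$, to the two local solutions so that their Cauchy data agree. Taking the real part completes the proof. \qed

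\section{Approximate solutions}\label{approx}
\subsection{Two-scale expansions}
We work on the set $\{z\geq-2L\}$. A function of $(t,x,\delta)$ belongs to $\cA^{i,j}$ if, for each $N$, it is a finite sum of \emph{inner} and \emph{outer} terms
\[\delta^{i'}\chi_0F(z,\xi)\quad(i'\geq i,\ F\in\cI^{j-i'}),\qquad
\delta^{j'}\chi(z)G\quad(j'\geq j,\ G\in\cO^{i-j'}),\]
and of a remainder that is $O(\delta^N)$ in $C^N$. Thus $i$ is the order in $\delta$ at fixed $z$, and $j$ is the order at a fixed point of $\Omega$.

In Case (II) we keep $\ep$ as a parameter and require all terms to be homogeneous. Bounds are then needed only on the compact shell $1\leq\varrho\leq2$, where $\hat\delta\asymp\delta$. The equations in Lemma \ref{inner} are solved at one point of $\Gamma$ and extended by scaling and rotation.

\begin{lemma}\label{calc}
\begin{itemize}
\item[(i)] $\cA^{i,j}\cA^{i',j'}\subset\cA^{i+i',j+j'}$. Smooth functions lie in $\cA^{0,0}$, $s\in\cA^{1,0}$, and $\delta\in\cA^{1,1}$. Vector fields tangent to $\Gamma$ preserve $\cA^{i,j}$, and arbitrary ones map it to $\cA^{i-1,j}$.
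\item[(ii)] Each $f\in\cA^{i,j}$ has unique leading coefficients $F\in\cI^{j-i}$ and $G\in\cO^{i-j}$ such that $f-\delta^i\chi_0F\in\cA^{i+\nu,j}$ and $f-\delta^j\chi(z)G\in\cA^{i,j+\nu}$.
\item[(iii)] Each $f\in\cA^{i,j}$ is $O(\delta^{\min(i,j)}L^C)$. If $i,j>0$, then $e^f-1-f\in\cA^{2i,2j}$. A series whose indices both tend to infinity has an asymptotic sum.
\end{itemize}
\end{lemma}

\begin{proof}
Since $s=\delta z$, each term in the expansion of $G$ at $s=0$ turns an outer term into an inner term with the same indices. Likewise, each term in the expansion of $F$ at $z=\infty$ turns an inner term into an outer one. In a product $FG$, expand $G$ to high order. In the product of $F$ with the remainder, expand $F$ to high order. What is left is $O(s^Kz^{-K})=O(\delta^K)$, up to logarithms, with $K$ as large as we wish. This proves the product rule. The rest of (i) follows from Taylor expansion in $s$ and termwise differentiation.

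For (ii), split off the first term of each expansion. The coefficients are unique because they can be read off at fixed $z$ and at fixed points of $\Omega$, respectively. The bound in (iii) holds termwise. The second claim in (iii) follows from Taylor's formula. The last is Borel's lemma, with cut-offs in $\hat\delta$.
\end{proof}

\subsection{The iteration}
Write $\phi=\Phi+\varphi$. We start from
\[\sigma^0=\tfrac\nu2\log(\delta k)+S(z),\qquad\varphi^0=\delta^2\chi_0\,\frac\omega k\,\theta(z).\]
Then $e^{2m\sigma^0}\in\cA^{1,0}$, $\nabla\sigma^0\in\cA^{-1,0}$ and $\varphi^0\in\cA^{2,1+\nu}$. Define spaces of corrections and of errors by
\[\cX^{i,j}=\{(\dot\phi,\dot\sigma):\ \dot\phi,\nabla\dot\phi\in\cA^{i+1,j},\ \dot\sigma\in\cA^{i,j}\},\qquad\cY^{i,j}=\cA^{i+1,j}\times\cA^{i,j}.\]

\begin{proposition}\label{formal}
There is a pair $(\varphi,\sigma)\in(\varphi^0,\sigma^0)+\cX^{\nu,1+\nu}$ for which $\cB$, $\cC$ and all their derivatives are $O(\delta^\infty)$ on $\{z\geq-2L\}$.
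\end{proposition}

\begin{proof}
By \eqref{euler},
\begin{align*}
\cB&=D\varphi+\tfrac12|\nabla\varphi|^2-h+e^{2m\sigma}-\tfrac{\delta^3}2(\Delta\sigma+|\nabla\sigma|^2),\\
\cC&=D\sigma+\tfrac12\Delta\Phi+\nabla\varphi\cdot\nabla\sigma+\tfrac12\Delta\varphi .
\end{align*}
Also $D\sigma^0+\frac12\Delta\Phi=\omega(zS'-\frac\nu2)+O(\delta^\infty)$. So at $(\varphi^0,\sigma^0)$ the error $(\cB,\cC)$ lies in $\cY^{0,1+\nu}$. Its leading inner coefficients are
\[k\bigl(W^{2m}-z-W''/(2W)\bigr)\qquad\text{and}\qquad\omega\bigl(zS'-\tfrac\nu2+S'\theta'+\tfrac12\theta''\bigr).\]
Both vanish, so the error lies in $\cY^{\nu,1+\nu}$.

Suppose the current approximation lies in $(\varphi^0,\sigma^0)+\cX^{\nu,1+\nu}$. Add $(\dot\phi,\dot\sigma)\in\cX^{i,j}$, where $i\geq\nu$ and $j\geq1+\nu$. By Lemma \ref{calc}, the error changes, modulo $\cY^{i+\nu,j+\nu}$, by the element of $\cY^{i,j}$ with components
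\begin{equation}\label{var}
\begin{aligned}
\dot\cB&=D\dot\phi+\nabla\varphi^0\cdot\nabla\dot\phi+2me^{2m\sigma^0}\dot\sigma-\tfrac{\delta^3}2(\Delta\dot\sigma+2\nabla\sigma^0\cdot\nabla\dot\sigma),\\
\dot\cC&=D\dot\sigma+\nabla\varphi^0\cdot\nabla\dot\sigma+\nabla\sigma^0\cdot\nabla\dot\phi+\tfrac12\Delta\dot\phi .
\end{aligned}
\end{equation}

\emph{Outer step.} Let the error lie in $\cY^{i,j}$ with $j=i+1$. Its leading outer coefficients are $G_1\in\cO^0$ and $G_2\in\cO^{-1}$. Solve \eqref{lineul} with $f_n=-G_n$, $n=1,2$. Write $\vartheta=\vartheta_0+\vartheta_1$, where $\vartheta_1\in\cO^1$ and $\vartheta_0$ is extended smoothly across $\Gamma$. The correction
\[\dot\phi=\delta^j\bigl(\vartheta_0+\chi(z)\vartheta_1\bigr),\qquad\dot\sigma=\delta^j\chi(z)\varsigma\]
lies in $\cX^{i,j}$. The leading outer coefficients of \eqref{var} are the left sides of \eqref{lineul}. So the new error lies in $\cY^{i,j+\nu}$.

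\emph{Inner step.} Let the error lie in $\cY^{i,j}$ with $j=i+1+\nu$. Its leading inner coefficients are $F_1\in\cI^\nu$ and $F_2\in\cI^{1+\nu}$. For $\alpha\in\cI^{1+\nu}$ and $\vartheta\in\cI^{\nu-1}$, the correction
\[\dot\phi=\delta^{i+2}\chi_0\vartheta,\qquad\dot\sigma=\delta^i\chi_0\alpha\]
lies in $\cX^{i,j}$. The leading inner coefficients of \eqref{var} are
\[k\mathcal L\alpha\qquad\text{and}\qquad k\bigl(\tfrac12\vartheta''+S'\vartheta'\bigr)+F_3,\]
where $F_3\in\cI^{1+\nu}$ depends only on $\alpha$. By Lemma \ref{inner} we can choose $\alpha$ to cancel $F_1$, and then $\vartheta$ to cancel $F_2+F_3$. The new error lies in $\cY^{i+\nu,j}$.

The two steps alternate indefinitely, starting with an outer step at $i=\nu$. An asymptotic sum of the corrections has the stated properties.
\end{proof}

\subsection{The far field in Case (II)}
Set $\ep=1$. By homogeneity, $(\phi,\sigma)$ is defined for small $\varrho$, and $\cB,\cC$ are $O(\varrho^\infty)$ with all derivatives. Restrict to $t\leq t_0$, with $t_0$ small. On a small fixed annulus $R_0\leq|x|\leq2R_0$, interpolate between $(\phi,\sigma)$ and $(0,-|x|)$, and use the latter pair for $|x|\geq2R_0$. The error now has bounded derivatives of all orders, and it is still $O(\varrho^\infty)$.

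Suppose that its Taylor series in $t$, at fixed $x\neq0$, begins with $t^{n-1}(b_n,c_n)$. The functions $b_n,c_n$ have bounded derivatives and are flat at $x=0$. Adding $-t^n(b_n,c_n)/n$ to $(\phi,\sigma)$ removes this term. The new error has the same bounds, since the derivatives of $(\phi,\sigma)$ grow at most like powers of $1/\varrho$. Add a Borel sum of these corrections. It has bounded derivatives and is flat at $x=0$, so it is $O(\varrho^\infty)$ and does not affect the expansions above. The error now vanishes to infinite order at $t=0$. It is therefore $O(t^\infty)$, uniformly on $\{z\geq-2L\}$, with all derivatives.

\subsection{Continuation into the vacuum}
Let $\chi_L=\chi(3+z/L)$, which is $0$ for $z\leq-2L$ and $1$ for $z\geq-L$. Let $\varphi_\Gamma=\chi_0\,\varphi(0,\xi)$ be the extension of the trace of $\varphi$. Define, for all $x$,
\[a=\chi_Le^\sigma,\qquad\phi=\Phi+\varphi_\Gamma+\chi_L(\varphi-\varphi_\Gamma),\qquad\psi_a=ae^{i\phi/\ep}.\]
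Nothing has changed on $\{z\geq-L\}$. On $\{z\leq-L\}$ we have $a=O(\ep^\infty)$ with all derivatives, because $W(-L)=O(e^{-cL^{3/2}})$. Put
\[\tD=\partial_t+\nabla\phi\cdot\nabla,\qquad\mathcal D=\tD+\tfrac12\Delta\phi,\qquad q=\phi_t+\tfrac12|\nabla\phi|^2+a^{2m}+\zeta,\]
\[e_1=\mathcal Da,\qquad e_2=qa-\tfrac{\ep^2}2\Delta a .\]
Since $\zeta a=0$, the error of $\psi_a$ in \eqref{nls} is $(i\ep e_1-e_2)e^{i\phi/\ep}$.

In the next two lemmas the time interval is $[0,T]$ in Case (I). In Case (II) they concern the rescaled function $\psi_a^\mu$ on $1\leq t\leq2$, with $\ep=\mu^{\lambda-2}$. All constants are uniform for small $\ep$.

\begin{lemma}\label{props}
\begin{itemize}
\item[(i)] The functions $a$ and $\nabla^2\phi$ are bounded. Each derivative of $a,\nabla\phi,q$ is bounded by a power of $1/\ep$. Each derivative of $e_1,e_2$ is $O(\ep^\infty)$ in $L^2\cap L^\infty$.
\item[(ii)] There is an $N$ such that, with $\eta=\ep^N$, $f=\eta/(a+\eta)$ and $Q=fq+2\ep^2$,
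\[Q\geq\ep^2,\qquad f|q|+f|\tD q|+\ep^2f^2|\nabla\Delta\phi|^2\leq CQ .\]
\item[(iii)] Near the support of $\nabla\zeta$ we have $a=0$ and $q\geq c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\{z\leq0\}$, Proposition \ref{formal} gives
\[\phi-\Phi=\varphi_\Gamma+\delta^2\chi_L\Bigl[\frac\omega k\theta(z)+O(\delta^\nu L^C)\Bigr].\]
Here $\varphi_\Gamma$ and all its derivatives are $O(\delta^{1+\nu}L^C)$. The bound on the remainder persists under $\delta\nabla$ and under tangent vector fields. By Lemma \ref{inner}(iv), for $z\leq0$,
\begin{equation}\label{ph}
|\nabla(\phi-\Phi)|\leq C\delta\min(\langle z\rangle,L),\qquad|\nabla^2\phi|\leq C,\qquad|\nabla^3\phi|\leq C\delta^{-1}\langle z\rangle^{1/2}.
\end{equation}
For $z\geq0$, $\nabla^2\phi$ is bounded because $\theta''$ is bounded and the Hessian of the correction lies in $\cA^{\nu,1+\nu}$. In the far field of Case (II) we use, before rescaling, that $\nabla^2\phi=O(\varrho^{-1})=O(t^{-1})$, that $a^{2m}=O(t^{2\beta-2})$, and that $a=O(e^{-|x|})$ for $|x|\geq R_0$. The rest of (i) follows from the construction.

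Let $z\leq-1$. Then
\[q=(\zeta-h)+a^{2m}+e,\qquad e:=D(\phi-\Phi)+\tfrac12|\nabla(\phi-\Phi)|^2,\]
and $|e|+|\tD e|=O(\delta^{1+\nu}L^C)=o(|s|)$. By \eqref{zeta}, $q\asymp|s|+a^{2m}$, which gives (iii). Since $D$ is tangent to $\Gamma$, \eqref{ph} gives $\tD(\zeta-h)=O(|s|)$. Also,
\begin{equation}\label{Da}
\tD a^{2m}=-m\Delta\phi\,a^{2m}+2ma^{2m-1}e_1 .
\end{equation}
Hence $|\tD q|\leq Cq$. Moreover, $\ep^2|\nabla\Delta\phi|^2\leq C\delta\langle z\rangle\leq Cq$. This proves (ii) for $z\leq-1$.

For $z\geq-1$ we have $a\geq\ep^C$, except in the region $|x|\geq R_0/\mu$ of Case (II). So $f\leq\ep^{N-C}$, and (ii) holds for large $N$. In the excepted region, $q$, $\tD q$ and $\nabla\Delta\phi$ are bounded before rescaling. After rescaling, $|q|+|\tD q|\leq C\mu^2\ep^2$ and $|\nabla\Delta\phi|\leq C$, which again gives (ii).
\end{proof}

\section{Linear stability}\label{stab}
Write a perturbation of $\psi_a$ as $ve^{i\phi/\ep}$, and let $v_1=\re v$. The linearization of \eqref{nls} is
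\begin{equation}\label{linnls}
i\ep\mathcal Dv=(\mathcal H-\zeta)v,\qquad\mathcal Hv:=-\tfrac{\ep^2}2\Delta v+qv+2ma^{2m}v_1 .
\end{equation}
With the real $L^2$ inner product, put
\[E=\langle\mathcal Hv,v\rangle,\qquad\cE=E+3\ep^2\|v\|_{L^2}^2 .\]

\begin{lemma}\label{energy}
We have $\ep^C\|v\|_{H^1}^2\leq\cE\leq\ep^{-C}\|v\|_{H^1}^2$. Along solutions of \eqref{linnls}, $|\cE'|\leq C\cE$.
\end{lemma}

\begin{proof}
Let $b=a+\eta$ and $w=v/b$. Then
\begin{equation}\label{gs}
q-\frac{\ep^2\Delta b}{2b}=fq+\frac{e_2}b,
\end{equation}
and integration by parts gives
\[E=\int\tfrac{\ep^2}2b^2|\nabla w|^2+\Bigl(fq+\frac{e_2}b\Bigr)|v|^2+2ma^{2m}v_1^2 .\]
Since $b\geq\ep^N$, the functions $e_n/b$ and their derivatives are $O(\ep^\infty)$. Therefore
\begin{equation}\label{coer}
\cE\asymp\int\ep^2b^2|\nabla w|^2+Q|v|^2+a^{2m}v_1^2 .
\end{equation}
In particular $\cE\geq c\ep^2\|v\|^2_{L^2}$. The comparison with $H^1$ now follows from the definition of $E$.

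The derivative $E'$ is $2\langle\mathcal Hv,\mathcal Dv\rangle$ plus the value that it would have if $\mathcal Dv=0$. By \eqref{linnls}, the first term equals $\ep\langle\nabla v,iv\nabla\zeta\rangle$. To compute the second, let
\[g:=\mathcal Db/b=\tfrac12f\Delta\phi+e_1/b .\]
If $\mathcal Dv=0$, then $|v|^2$ and $v_1^2$ satisfy the continuity equation with velocity $\nabla\phi$, and $\tD w=-gw$. The function $b^2$ satisfies that equation with source $2gb^2$. The two terms containing $g|\nabla w|^2$ cancel, and we obtain
\begin{align*}
E'={}&\ep\langle\nabla v,iv\nabla\zeta\rangle-\ep^2\int b^2\re\bigl\{\nabla^2\phi(\nabla w,\nabla\bar w)+w\nabla\bar w\cdot\nabla g\bigr\}\\
&+\int\tD\Bigl(fq+\frac{e_2}b\Bigr)|v|^2+2m\int(\tD a^{2m})v_1^2 .
\end{align*}
We have $\tD f=f(\frac12\Delta\phi-g)=O(f)$. By Lemma \ref{props}, \eqref{Da} and \eqref{coer}, every term is $O(\cE)$, provided that $\ep^2\|v\nabla g\|^2_{L^2}\leq C\cE$. Now
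\[\nabla g=\tfrac12f\nabla\Delta\phi+\tfrac12\Delta\phi\,\nabla f+O(\ep^\infty),\]
and the first term is covered by Lemma \ref{props}(ii). It remains to bound
\[K:=\|v\nabla f\|_{L^2}^2=\int\eta^2|w|^2|\nabla\log b|^2 .\]
Insert $|\nabla\log b|^2=\Delta b/b-\Delta\log b$ and integrate by parts. This gives
\[K\leq\int f^2\frac{\Delta b}b|v|^2+2K^{1/2}\|\eta\nabla w\|_{L^2}.\]
By \eqref{gs}, $\ep^2f^2|\Delta b|/b\leq2f|q|+O(\ep^\infty)\leq CQ$. Since $\eta\leq b$, we conclude that $\ep^2K\leq C\cE$.

Finally, \eqref{linnls} and the boundedness of $a$ give
\[\Bigl|\frac d{dt}\,\ep^2\|v\|_{L^2}^2\Bigr|\leq C\ep\int a^{2m}|v_1||v|\leq C\cE .\qedhere\]
\end{proof}

Let $\mathcal U(t,t')$ be the real-linear propagator of the linearized equation in the original gauge,
\begin{equation}\label{orig}
i\ep\tilde v_t+\tfrac{\ep^2}2\Delta\tilde v=(m+1)|\psi_a|^{2m}\tilde v+m|\psi_a|^{2m-2}\psi_a^2\,\overline{\tilde v}.
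\end{equation}

\begin{proposition}\label{prop}
For each $n\geq1$ there is an $M_n$ such that $\|\mathcal U(t,t')\|_{H^n\to H^n}$ is bounded by
\begin{itemize}
\item $\ep^{-M_n}$ for $0\leq t'\leq t\leq T$, in Case (I);
\item $C_n(t')^{-M_n}$ for $0<t'\leq t\leq t_0$ and $\ep=1$, in Case (II).
\end{itemize}
\end{proposition}

\begin{proof}
Let $n=1$. In Case (I) the claim follows from Lemma \ref{energy}, since multiplication by $e^{\pm i\phi/\ep}$ costs a power of $\ep$.

In Case (II), apply the lemma on each interval $[\mu^\lambda,2\mu^\lambda]$, for $\mu^\lambda=t',2t',4t',\dots$. In the unscaled variables, $\cE$ is a constant multiple of $E+3\mu^{-2}\|v\|_{L^2}^2$, where $E$ is formed with $\ep=1$ and does not depend on $\mu$. This quantity grows by a bounded factor on each interval, and it decreases when $\mu$ is increased. There are $O(|\log t'|)$ intervals, so the total growth is a power of $1/t'$.

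A spatial derivative of $\tilde v$ of order $n$ solves \eqref{orig} with a source. The $H^1$ norm of that source is at most $\|\tilde v\|_{H^n}$ times a power of $1/\ep$ in Case (I), or of $1/t$ in Case (II). Duhamel's formula and induction on $n$ finish the proof.
\end{proof}

\section{Resolution of Case (I)}\label{I}
Part (a) of Theorem \ref{thm1} follows from Proposition \ref{formal} and Lemma \ref{calc}(iii).

\subsection{Prepared data}
Let $n>d/2$ and $\tilde v=\psi-\psi_a$. The space $H^n$ is an algebra and the nonlinearity is a polynomial. So, as long as $\|\tilde v\|_{H^n}\leq1$, Proposition \ref{prop} gives
\[\|\tilde v(t)\|_{H^n}\leq\ep^{-M_n}\Bigl(\ep^N+\ep^{-C}\sup_{[0,t]}\|\tilde v\|_{H^n}^2+O(\ep^\infty)\Bigr),\]
with $C$ independent of $N$. Take $M>M_n+C+1$ and $N\geq2M$. For small $\ep$, the bound $\|\tilde v\|_{H^n}\leq\ep^{N-M}$ then improves itself by a factor $\frac12$. By continuity and the local theory, the solution exists and obeys this bound on $[0,T]$. This proves (b).

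\subsection{General data}
Let $h_*=h-\zeta$. Young's inequality shows that $R\geq0$. More precisely, $R\geq c|\rho-(h_*)_+^\nu|^{m+1}$, and $R\geq c|s|\rho$ off $\Omega$. In particular $\int\rho\leq C(1+\mathcal M)$. The momentum $J=\ep\operatorname{Im}(\bar\psi\nabla\psi)$ satisfies
\[\rho_t+\operatorname{div}J=0,\qquad J_t+\ep^2\operatorname{div}\re(\nabla\psi\otimes\nabla\bar\psi)+\tfrac m{m+1}\nabla\rho^{m+1}=\tfrac{\ep^2}4\nabla\Delta\rho .\]
Put $\Psi=(\ep\nabla-iu)\psi$. Using these laws, conservation of energy, and $Du+\nabla h=0$, we compute
\begin{align*}
\mathcal M'={}&-\int\re\nabla^2\Phi(\Psi,\bar\Psi)-m\int R\,\Delta\Phi-\int\rho\,(Dh_*+mh_*\Delta\Phi)\\
&+\int(J-\rho u)\cdot\nabla\zeta+\frac{\ep^2}4\int\rho\,\Delta^2\Phi .
\end{align*}
The third integrand vanishes in $\Omega$ and is $O(|s|\rho)$ outside. We also have $|J-\rho u|\leq|\psi||\Psi|$, and $\rho\leq CR$ on the support of $\nabla\zeta$. Hence $\mathcal M'\leq C(\mathcal M+\ep^2)$. Gronwall's inequality gives the estimate in (c), and the lower bounds on $R$ give the convergence. This completes the proof of Theorem \ref{thm1}.

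\section{Resolution of Case (II)}\label{II}
Let $m$ and $\lambda$ be as in Proposition \ref{cavity}, and let $\ep=1$. The error $\mathcal R$ of $\psi_a$ in \eqref{nls} is $O(t^\infty)$ in every $H^n$. We solve
\[\tilde v(t)=-i\int_0^t\mathcal U(t,t')\bigl[\mathcal N(\tilde v)-\mathcal R\bigr](t')\,dt',\]
where $\mathcal N$ collects the terms of the nonlinearity that are at least quadratic in $\tilde v$. Since $\mathcal U$ is only real-linear, the factor $-i$ is understood to act on the bracket before $\mathcal U$ is applied.

Fix $n>d/2$. On the set $\{\|\tilde v(t)\|_{H^n}\leq t^M,\ 0<t\leq T\}$, the map $\mathcal N(\cdot)(t)$ is Lipschitz in $H^n$ with constant $O(t^{M-C})$, where $C$ does not depend on $M$. By Proposition \ref{prop}, the integral equation defines a contraction of this set when $M>M_n+C$ and $T$ is small. The fixed point is radial, by uniqueness.

The same argument works for larger $n$ and $M$ on shorter intervals, and it gives the same solution there. Higher regularity persists as long as the solution is bounded. So $\psi=\psi_a+\tilde v$ is a solution in $C^\infty((0,T];H^\infty)$, and $\tilde v=O(t^\infty)$ in every $H^n$.

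We have $a^{2m}\leq Ct^{2\beta-2}$ everywhere, and $a^{2m}\sim h\asymp t^{2\beta-2}$ at $y=2$. Also $a=0$ for $y\leq b<1$ and small $t$. This gives (a) and (c), with $t$ in place of $T-t$.

For (b), consider $\psi^\mu(1,\cdot)$ from \eqref{scale}, with $\mu=t^\beta$ and $\ep=\mu^{\lambda-2}$. This function is bounded uniformly in $\mu$. Let $\chi_1$ be a cut-off supported in a part of the fluid where $u(1,\cdot)\neq0$. Then
\[\|\chi_1\psi^\mu\|_{L^2}\leq C,\qquad\|\chi_1\psi^\mu\|_{H^1}\geq c/\ep .\]
By interpolation, $\|\chi_1\psi^\mu\|_{H^r}\geq c\ep^{-r}$ for $r\geq1$. Splitting into low and high frequencies shows that
\[\|\chi_1\psi^\mu\|_{H^r}\leq C\bigl(\|\psi^\mu\|_{\dot H^r}+\|\psi^\mu\|_{L^\infty}\bigr).\]
Hence $\|\psi^\mu\|_{\dot H^r}\geq c\ep^{-r}$, that is,
\[\|\psi(t)\|_{\dot H^r}\geq c\,\mu^{d/2-(\lambda-1)(r+\nu)}.\]
The exponent is negative when $r>\frac d{2(\lambda-1)}-\nu$, and this threshold tends to $1$ as $m\to\infty$. The function $\overline{\psi(T-t,x)}$ also solves \eqref{nls}, and it has all the properties stated in Theorem \ref{thm2}. \qed

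\begin{thebibliography}{99}
\bibitem{ac} T. Alazard and R. Carles, \emph{Supercritical geometric optics for nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 194 (2009).
\bibitem{an} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem{bcgs} K. Buck, A. Carballeira, J. G\'omez-Serrano and J. Shi, \emph{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five}, arXiv:2609.23685.
\bibitem{cgss} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, \emph{Non-radial implosion for the defocusing nonlinear Schr\"odinger equation in $\mathbb T^d$ and $\RR^d$}, arXiv:2410.04532.
\bibitem{cr} D. Chiron and F. Rousset, \emph{Geometric optics and boundary layers for nonlinear-Schr\"odinger equations}, Comm. Math. Phys. 288 (2009).
\bibitem{cs} D. Coutand and S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012).
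\bibitem{dps} F. Dalfovo, L. Pitaevskii and S. Stringari, \emph{Order parameter at the boundary of a trapped Bose gas}, Phys. Rev. A 54 (1996).
\bibitem{gp} C. Gallo and D. Pelinovsky, \emph{On the Thomas--Fermi ground state in a harmonic potential}, Asymptot. Anal. 73 (2011).
\bibitem{ge} P. G\'erard, \emph{Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire}, S\'eminaire EDP, \'Ecole Polytechnique (1992--93).
\bibitem{gr} E. Grenier, \emph{Semiclassical limit of the nonlinear Schr\"odinger equation in small time}, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{gri} D. Grieser, \emph{Scales, blow-up and quasimode constructions}, Contemp. Math. 700 (2017).
\bibitem{hm} S. P. Hastings and J. B. McLeod, \emph{A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg--de Vries equation}, Arch. Ration. Mech. Anal. 73 (1980).
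\bibitem{hu} C. Hunter, \emph{On the collapse of an empty cavity in water}, J. Fluid Mech. 8 (1960).
\bibitem{it} M. Ifrim and D. Tataru, \emph{The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach}, Ann. Inst. H. Poincar\'e C 41 (2024).
\bibitem{jm} J. Jang and N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{je} H. K. Jenssen, \emph{1-D isentropic Euler flows: self-similar vacuum solutions}, arXiv:2312.07689.
\bibitem{jt} H. K. Jenssen and C. Tsikkou, \emph{On similarity flows for the compressible Euler system}, arXiv:1806.00918.
\bibitem{ks} G. Karali and C. Sourdis, \emph{The ground state of a Gross--Pitaevskii energy with general potential in the Thomas--Fermi limit}, Arch. Ration. Mech. Anal. 217 (2015).
\bibitem{kim} J. Kim, \emph{On smooth self similar solution to compressible Euler equation with physical vacuum}, arXiv:2608.30443.
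\bibitem{lm} L. Lassoued and P. Mironescu, \emph{Ginzburg--Landau type energy with discontinuous constraint}, J. Anal. Math. 77 (1999).
\bibitem{laz} R. B. Lazarus, \emph{Self-similar solutions for converging shocks and collapsing cavities}, SIAM J. Numer. Anal. 18 (1981).
\bibitem{lz} F. Lin and P. Zhang, \emph{Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain}, Arch. Ration. Mech. Anal. 179 (2006).
\bibitem{lima} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications}, Vol. I, Springer, 1972.
\bibitem{liu} T.-P. Liu, \emph{Compressible flow with damping and vacuum}, Japan J. Indust. Appl. Math. 13 (1996).
\bibitem{mrrs} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022).
\bibitem{oa} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus}, preprint (2026), github.com/openai/math.
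\bibitem{ra} Lord Rayleigh, \emph{On the pressure developed in a liquid during the collapse of a spherical cavity}, Philos. Mag. 34 (1917).
\bibitem{swz} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.
\end{thebibliography}

\end{document}
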